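\documentclass{article}
\usepackage[textwidth=152mm]{geometry}
\usepackage{amssymb,mathtools,bm,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\E}{\mathrm E}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cost}{cost}

\title{An Approximation Scheme for Preemptive Stochastic Scheduling on Identical Machines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When job lengths are uncertain, preemption allows a scheduler to revise its choices as it learns. For minimizing the expected total weighted completion time of preemptive stochastic jobs with release dates on identical machines, the best published guarantee is the factor~$2$ obtained by Megow and Vredeveld in 2006, although the deterministic problem has an approximation scheme. We close this gap. For every $\eps>0$ we give a deterministic policy whose cost is within a factor $1+\eps$ of the optimal adaptive policy and whose running time is a function of $\eps$ times a fixed polynomial in the input size. The number of machines is part of the input, and the processing times may have arbitrary independent distributions with finite support. A fully polynomial scheme is impossible unless $\mathrm P=\mathrm{NP}$. Like J\"ager's policies for non-preemptive jobs, our policy bases its decisions on the surrogate cost of a virtual schedule. We show that over a bounded time horizon such a surrogate can be made accurate up to a small additive error, and that an additive error is good enough.
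\end{abstract}

\section{Introduction}

This paper is about scheduling $n$ stochastic jobs preemptively on $m$ identical machines. Job~$j$ has a weight $w_j>0$, an integer release date $r_j\ge0$, and a random processing time~$\bm p_j$. The processing times are independent. Each takes finitely many positive integer values, which are listed in the input with their probabilities. A job may be interrupted at any moment and resumed on any machine, but it cannot run on two machines at once. We call the time it has spent on the machines its \emph{service}. The job finishes when its service reaches $\bm p_j$, and only then is this value revealed. In $3$-field notation the problem is $\mathrm P\mid \bm p_j\sim\mathrm{stoch},\ r_j,\ \mathrm{pmtn}\mid\E[\sum w_j\bm C_j]$.

A \emph{scheduling policy} takes decisions at time~$0$, whenever a job finishes, and at further times of its own choice, finitely often in every realization; cf.~\cite{MRW84}. Each decision selects at most $m$ released, unfinished jobs, which are processed until the next decision. It may depend on the input, on the past, and on independent coin tosses. With $\bm C_j^\Pi$ denoting the completion time of $j$ under the policy $\Pi$, we write
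\[\cost(\Pi)\coloneqq\E\biggl[\,\sum_{j=1}^n w_j\bm C_j^\Pi\biggr],\qquad \OPT\coloneqq\inf_\Pi\cost(\Pi).\]
The \emph{performance guarantee} of a policy is an upper bound on $\cost(\Pi)/\OPT$ that holds for all instances. Its \emph{running time} is the total computation time for all its decisions in the worst realization.

\subsection{Related work}

\paragraph{Preemptive stochastic scheduling}
On a single machine without release dates, the priority rule now known as the Gittins index policy is optimal, as shown by Konheim~\cite{Kon68} and Sevcik~\cite{Sev74}. Weiss~\cite{Wei95} proved that on parallel machines this rule is optimal up to an additive term that depends on the distributions. The first constant performance guarantee is due to Megow and Vredeveld~\cite{MV14}. Their policy has guarantee~$2$ for identical machines with release dates and also works online, and their analysis is tight. They divide each job into \emph{quanta} according to its Gittins index, a device that we use as well. To our knowledge, no guarantee below~$2$ has been published for arbitrary distributions, not even for two machines without release dates or for one machine with release dates.

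\paragraph{Non-preemptive stochastic scheduling}
Starting with M\"ohring, Schulz, and Uetz~\cite{MSU99}, most guarantees for non-preemptive jobs have depended on the coefficients of variation. Schulz~\cite{Sch08} starts the jobs at their $\alpha_j$-points in a virtual preemptive schedule. J\"ager~\cite{Jag22} uses the cost of such a schedule as a surrogate to assign jobs greedily to unrelated machines. Guarantees that do not depend on the distributions are known for unit weights~\cite{IMP15,GMZ23}. For Bernoulli jobs with unit weights there are a polynomial-time approximation scheme for a constant number of sizes~\cite{AHSU25} and a quasi-polynomial one for arbitrary sizes~\cite{Hwa26}. Computing the optimal cost is \#P-hard~\cite{MPUZ26}.

\paragraph{Other models}
For deterministic processing times our problem is strongly NP-hard already on one machine~\cite{LLLR84}, and Afrati et al.~\cite{Afr99} gave an approximation scheme for any number of machines. At the other extreme, non-clairvoyant algorithms know nothing about the processing times. They achieve the ratio~$2$ on one machine with release dates~\cite{JSSW23} and on identical or even unrelated machines without release dates~\cite{BBEM12,JLZ26}, which is optimal for such algorithms~\cite{MPT94}. So in these settings the stochastic information has not yet led to a better constant. Approximation schemes against adaptive policies are known for stochastic knapsack with a slightly enlarged capacity~\cite{LY13} and for a class of related dynamic programs~\cite{FLX18}. These are maximization problems in which an item cannot be resumed.

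\subsection{Results and methodology}

We show that the stochastic problem can be approximated as well as the deterministic one. For every $\eps>0$ we obtain a deterministic policy with performance guarantee $1+\eps$ whose running time is $f(\eps)$ times a fixed polynomial in the input size (Theorem~\ref{thm:main}). By the strong NP-hardness mentioned above, $f$ cannot be polynomial in $1/\eps$ unless $\mathrm P=\mathrm{NP}$.

Our approach shares a design principle with that of J\"ager~\cite{Jag22}. He replaces the jobs by deterministic counterparts and schedules these virtually by the preemptive \emph{weighted shortest processing time} (WSPT) rule. The cost of the virtual schedule serves as a surrogate on which all allocation decisions are based, and the real jobs follow the virtual schedule. This loses constant factors. We show that for preemptive jobs and a bounded time horizon~$T$, the loss can be reduced to $\eta WT$, where $W$ is the total weight and $\eta>0$ is arbitrary.

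If there are few machines, we represent each job of small weight by one counterpart per quantum. The WSPT schedule of the counterparts then bounds the progress of any policy, not only in expectation but in every realization, up to an error of small variance. This stronger form is needed because an adaptive policy can shift machine time between jobs in response to its luck. The constantly many jobs of large weight are kept stochastic, and a dynamic program divides the machine time between them and the virtual schedules. If there are many machines, the virtual schedule comes from a linear program. Each job follows it with an individual offset $\alpha_j$, chosen greedily so as to minimize a quadratic surrogate cost.

An error of $\eta WT$ may be far larger than $\OPT$, since most of the weight may finish long before time~$T$. We therefore work in stages. Each stage plans afresh for the jobs that are actually left, so that its error is proportional to the weight that the policy carries into it. By ending each stage where the surrogate cost increases least, we ensure that the errors of all stages add up to $O(\eps)\cdot\OPT$.

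Several tools are borrowed. Stages of geometrically growing length are classical~\cite{HSSW97}, and Sitters~\cite{Sit21} showed for deterministic minimum latency problems that restarting after each stage can be almost free. The stopping problem in Lemma~\ref{lem:lower} and the relaxation of capacity constraints to their expectations go back to Whittle~\cite{Whi80,Whi88}. Random offsets are a standard way of smoothing congestion~\cite{LMR94}. Anari et al.~\cite{ANSS19} combine exact dynamic programs for small capacities with relaxations for large ones in a different problem.

\subsection{Outline}

Section~\ref{sec:counterparts} introduces the counterparts and compares their WSPT schedule to arbitrary policies. In Section~\ref{sec:main} we derive the approximation scheme from a result for a bounded time horizon. That result is proved in Section~\ref{sec:horizon}, first for many and then for few machines. Section~\ref{sec:conclusion} lists some remaining questions.

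\section{Deterministic counterparts and their WSPT schedule}\label{sec:counterparts}

We say that job~$j$ is \emph{tested} whenever its service reaches a possible value of $\bm p_j$. The test \emph{succeeds} if the job finishes at this moment, and it \emph{fails} otherwise. The tests in a run of a policy are numbered chronologically, with ties broken by job index. We first record two standard consequences of non-anticipativity.

\begin{lemma}\label{lem:basic}
Let $\Pi$ be a policy.
\begin{enumerate}
\item[(a)] For every job~$j$ there is a random function $\bm a_j$, independent of $\bm p_j$, such that the service of $j$ at time~$t$ is $\min\{\bm p_j,\bm a_j(t)\}$. This function is non-decreasing and $1$-Lipschitz, and it vanishes on $[0,r_j]$.
\item[(b)] Condition on the coins of $\Pi$ and on the outcomes of the first $\nu$ tests, or of all tests up to some decision. Then the run is determined up to the next test. The processing times of the unfinished jobs are independent, and each has its original distribution conditioned on the failure of its tests so far.
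\end{enumerate}
\end{lemma}
\begin{proof}
Fix the coins. Two runs agree until some test has different outcomes in them. For~(a), let $\bm a_j(t)$ be the service of $j$ in the run in which $\bm p_j$ is replaced by its largest possible value. This run does not depend on $\bm p_j$, and it agrees with the true run until $j$ finishes there. For~(b), a vector of processing times produces the given outcomes if and only if each entry is consistent with the given tests of its job. Hence we condition on a product event.
\end{proof}

Fix a cut-off $\delta>0$. For a job~$j$ let $x_1<\dots<x_\ell$ be the possible values of $\bm p_j$ that are at most~$\delta$, and let $x_0\coloneqq0$. Consider the points
\[Q_i\coloneqq\bigl(\E[\min\{\bm p_j,x_i\}],\ w_j\Pr[\bm p_j\le x_i]\bigr),\qquad i=0,\dots,\ell.\]
Both coordinates increase strictly with~$i$. If $Q_i$ and $Q_{i'}$ are consecutive vertices of the upper concave hull of these points, then the service interval $(x_i,x_{i'}]$ is called a \emph{quantum} of~$j$. Its \emph{deterministic counterpart} is a job whose processing time $q$ and weight $v$ are given by $(q,v)\coloneqq Q_{i'}-Q_i$. Thus $q\le\delta$ is the expected service that $j$ needs within the quantum, and $v\le w_j$ is $w_j$ times the probability that $j$ finishes within it. The ratios $v/q$ decrease strictly from one quantum of $j$ to the next. Consequently, for all $\lambda\ge0$,
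\begin{equation}\label{eq:V}
V_j(\lambda)\coloneqq\sum_{\text{quanta of }j}(v-\lambda q)^+=\max_{0\le i\le\ell}\bigl(w_j\Pr[\bm p_j\le x_i]-\lambda\,\E[\min\{\bm p_j,x_i\}]\bigr),
\end{equation}
where $x^+\coloneqq\max\{x,0\}$.

For a job set~$J$, the \emph{WSPT schedule of $J$} processes the counterparts of all its quanta on a single machine, starting at time~$0$, in non-increasing order of $v/q$. Let $R_J(y)$ be the weight processed up to time~$y$, where the counterpart in progress is counted proportionally. The integral over time of the unprocessed weight is the weighted sum of mean busy times, the quantity underlying the surrogate cost in~\cite{Jag22}. If $\lambda$ is the ratio of the counterpart processed immediately after time~$y$, or $\lambda=0$ if there is none, then
\begin{equation}\label{eq:R}
R_J(y)=\lambda y+\sum_{j\in J}V_j(\lambda).
\end{equation}

The following lemma plays the role of the lower bound \cite[Lemma~1]{Jag22}, but it holds realization by realization.

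\begin{lemma}\label{lem:lower}
Let $\Pi$ be a policy, let $J$ be a set of jobs, and let $t,y\ge0$. Let $\bm D$ be the total weight of the jobs $j\in J$ with $\bm p_j\le\delta$ and $\bm C_j^\Pi\le t$, and let $\bm Y$ be the total service of the jobs in $J$ at time~$t$. There is a random variable $\bm M$ with $\E[\bm M^2]\le\sum_{j\in J}w_j^2$ such that
\[\bm D\le R_J(y)+\bm M\qquad\text{in every realization with }\bm Y\le y.\]
\end{lemma}
\begin{proof}
Choose $\lambda$ as in \eqref{eq:R}. For $j\in J$ let $\rho_{j,i}\coloneqq\Pr[\bm p_j=x_i\mid\bm p_j\ge x_i]$, and define
\[V_{j,\ell}\coloneqq0,\qquad V_{j,i-1}\coloneqq\bigl(\rho_{j,i}w_j+(1-\rho_{j,i})V_{j,i}-\lambda(x_i-x_{i-1})\bigr)^+\quad\text{for }i=\ell,\dots,1.\]
By induction, $0\le V_{j,i}\le w_j$. The recursion solves the problem of when to abandon $j$ if its completion earns $w_j$ and each unit of service costs~$\lambda$. Unrolling it yields the maximum in \eqref{eq:V}, so $V_{j,0}=V_j(\lambda)$.

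From now on we only consider tests of jobs in $J$ that take place up to time~$t$ and at a service of at most~$\delta$. Each $j\in J$ has an account, which holds $V_{j,i}$ after $i$ failed tests and $w_j$ after a successful test. Let $\bm\xi$ be the indicator that the $i$-th test of $j$ succeeds. This test changes the account by
\[V_{j,i}+\bm\xi(w_j-V_{j,i})-V_{j,i-1}\le(w_j-V_{j,i})(\bm\xi-\rho_{j,i})+\lambda(x_i-x_{i-1}).\]
Let $\bm M$ be the sum of the terms $(w_j-V_{j,i})(\bm\xi-\rho_{j,i})$ over all tests considered. The accounts initially sum to $\sum_{j\in J}V_j(\lambda)$, and at time~$t$ they sum to at least $\bm D$. Therefore
\[\bm D\le\sum_{j\in J}V_j(\lambda)+\lambda\bm Y+\bm M,\]
and by \eqref{eq:R} this is at most $R_J(y)+\bm M$ if $\bm Y\le y$.

By Lemma~\ref{lem:basic}(b), the terms of $\bm M$ are martingale differences in the order of the tests. The conditional second moment of a term is at most $w_j^2\rho_{j,i}$, which is the conditional expectation of $w_j^2\bm\xi$. Since at most one test of each job succeeds, $\E[\bm M^2]\le\sum_{j\in J}w_j^2$.
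\end{proof}

\section{Scheduling on identical machines}\label{sec:main}

This section is devoted to our main result.

\begin{theorem}\label{thm:main}
There is a function $f$ such that for every $\eps>0$ the problem $\mathrm P\mid \bm p_j\sim\mathrm{stoch},\ r_j,\ \mathrm{pmtn}\mid\E[\sum w_j\bm C_j]$ has a deterministic policy with performance guarantee $1+\eps$ whose running time is $f(\eps)$ times a fixed polynomial in the input size.
\end{theorem}

Let $\bm U^\Pi(t)$ be the total weight of the jobs, released or not, that are unfinished at time~$t$ under $\Pi$. Then $\cost(\Pi)=\E[\int_0^\infty\bm U^\Pi(t)\dif t]$. For a horizon $T>0$ we define
\[\cost_T(\Pi)\coloneqq\E\biggl[\int_0^T\bm U^\Pi(t)\dif t\biggr]=\E\biggl[\,\sum_{j=1}^nw_j\min\{\bm C_j^\Pi,T\}\biggr],\qquad\OPT_T\coloneqq\inf_\Pi\cost_T(\Pi).\]
Here a policy need not finish all jobs. The following proposition is proved in Section~\ref{sec:horizon}.

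\begin{proposition}\label{prop:horizon}
Given an instance with total weight~$W$ and rational numbers $T,\eta>0$, one can compute a number $\Phi_T$ and a deterministic policy $\Pi_T$ with
\[\cost_T(\Pi_T)-\eta WT\le\Phi_T\le\OPT_T+\eta WT.\]
The time for this computation and for executing $\Pi_T$ is bounded by a function of $\eta$ times a fixed polynomial in the encoding length of the instance and of~$T$.
\end{proposition}

We call $\Phi_T$ the \emph{surrogate cost} for the horizon~$T$. Assume that $s\coloneqq1/\eps$ is an integer with $s\ge16$, and let
\[\eta\coloneqq\eps\cdot4^{-s},\qquad B\coloneqq\max_jr_j+\sum_j\max\bm p_j,\qquad\kappa\coloneqq\lceil\log_2(B/\eps)\rceil,\qquad\bm\theta_0\coloneqq\eps,\]
where $\max\bm p_j$ is the largest possible value of $\bm p_j$. Our policy runs through the stages $k=0,\dots,\kappa-1$, each of which consists of three steps.
\begin{enumerate}
\item Form the instance $\bm I_k$ of all unfinished jobs, with their original weights and release dates. The processing time of job $j$ in $\bm I_k$ is the full time $\bm p_j$, conditioned on exceeding the current service of~$j$. Let $\bm W_k$ be the total weight of $\bm I_k$.
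\item Apply Proposition~\ref{prop:horizon} to $\bm I_k$ for the horizons $2^i\bm\theta_k$, $i=s,\dots,2s$. Among the horizons $T=2^i\bm\theta_k$ with $i>s$, choose one that minimizes the increase $\Phi_T-\Phi_{T/2}$, and set $\bm\theta_{k+1}\coloneqq T$.
\item Run $\Pi_T$ for $T$ time units, starting its clock at~$0$ and pretending that no job has received any service. Whenever $\Pi_T$ processes a job that has in fact finished, leave the machine idle.
\end{enumerate}
After the last stage, the remaining jobs are processed one after another. Their total weight is denoted by $\bm W_\kappa$.

In step~3 the real service of an unfinished job is at least its pretended service. So we always know in time when a job finishes under $\Pi_T$, and the real unfinished weight never exceeds the pretended one. By Lemma~\ref{lem:basic}(b), given the history $\mathcal H_k$ before stage~$k$, the processing times of the unfinished jobs are distributed as in $\bm I_k$. This history determines $\bm I_k$, $\bm\theta_k$, and $\bm\theta_{k+1}$. All horizons in stage~$k$ are at most $4^s\bm\theta_k$, so the error term in each application of Proposition~\ref{prop:horizon} is at most $\eps\bm\theta_k\bm W_k$.

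For the analysis, fix an arbitrary policy $\Pi$ for the original instance, run on the same processing times as our policy. With $\bm\theta_{\kappa+1}\coloneqq\infty$, define for $k=0,\dots,\kappa$
\[\beta_k\coloneqq\E[\bm\theta_k\bm W_k],\qquad c_k\coloneqq\E\biggl[\int_{\bm\theta_k}^{\bm\theta_{k+1}}\bm U^\Pi(t)\dif t\biggr].\]
Clearly $\sum_kc_k\le\cost(\Pi)$.

\begin{lemma}\label{lem:replay}
For every $k<\kappa$ and every horizon $T\ge\bm\theta_k$ determined by $\mathcal H_k$,
\[\OPT_T(\bm I_k)\le\bm\theta_k\bm W_k+\E\biggl[\int_{\bm\theta_k}^T\bm U^\Pi(t)\dif t\biggm|\mathcal H_k\biggr].\]
\end{lemma}
\begin{proof}
Given $\mathcal H_k$, the processing times of the jobs outside $\bm I_k$ are known. Running $\Pi$ with these jobs replaced by idle time is therefore a policy for $\bm I_k$. Its unfinished weight at time~$t$ is at most $\min\{\bm W_k,\bm U^\Pi(t)\}$. Use the first bound before time $\bm\theta_k$ and the second one afterwards.
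\end{proof}

The next lemma shows that the choice of the horizon keeps the terms $\beta_k$ small.

\begin{lemma}\label{lem:carry}
For every $k<\kappa$ we have $\beta_{k+1}\le8\eps\beta_k+2\eps(c_k+c_{k+1})$.
\end{lemma}
\begin{proof}
Condition on $\mathcal H_k$, and let $T\coloneqq\bm\theta_{k+1}$ and $e\coloneqq\eps\bm\theta_k\bm W_k$. During $[0,T/2]$ the policy $\Pi_T$ incurs an expected cost of at least $\OPT_{T/2}(\bm I_k)$. During $[T/2,T]$ its unfinished weight is at least $\bm W_{k+1}$. Hence
\[\frac T2\,\E[\bm W_{k+1}\mid\mathcal H_k]\le\cost_T(\Pi_T)-\OPT_{T/2}(\bm I_k)\le\Phi_T-\Phi_{T/2}+2e.\]
The $s$ increases compared in step~2 form a telescoping sum, and we chose the smallest one. As all surrogate costs are at least $-e$, this gives
\[\Phi_T-\Phi_{T/2}\le\eps\bigl(\Phi_{4^s\bm\theta_k}-\Phi_{2^s\bm\theta_k}\bigr)\le\eps\bigl(\OPT_{4^s\bm\theta_k}(\bm I_k)+2e\bigr).\]
In every realization $4^s\bm\theta_k\le\bm\theta_{k+2}$, so Lemma~\ref{lem:replay} implies $\E[\OPT_{4^s\bm\theta_k}(\bm I_k)]\le\beta_k+c_k+c_{k+1}$. Taking expectations, we obtain
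\[\frac{\beta_{k+1}}2\le\eps(\beta_k+c_k+c_{k+1})+2\eps^2\beta_k+2\eps\beta_k\le4\eps\beta_k+\eps(c_k+c_{k+1}).\qedhere\]
\end{proof}

It remains to add up the stages.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
All processing times are at least~$1$, so $\beta_0=\eps\sum_jw_j\le\eps\cost(\Pi)$. Together with Lemma~\ref{lem:carry} this yields $\sum_k\beta_k\le5\eps\cost(\Pi)+8\eps\sum_k\beta_k$. Since $\eps\le1/16$, it follows that
\[\sum_{k=0}^\kappa\beta_k\le10\eps\cost(\Pi).\]

Given $\mathcal H_k$, the expected integral of our unfinished weight over stage~$k$ is at most $\cost_T(\Pi_T)\le\OPT_T(\bm I_k)+2\eps\bm\theta_k\bm W_k$, where $T=\bm\theta_{k+1}$. By Lemma~\ref{lem:replay}, stage~$k$ thus contributes at most $c_k+(1+2\eps)\beta_k$ to our cost. The last stage has length $\bm\theta_\kappa\ge2^\kappa\eps\ge B$. After it, all jobs are released, and finishing them takes at most $B\le\bm\theta_\kappa$ time units, which contributes at most $\beta_\kappa$. In total, our cost is at most
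\[\sum_{k=0}^\kappa\bigl(c_k+(1+2\eps)\beta_k\bigr)\le(1+12\eps)\cost(\Pi).\]
As $\Pi$ was arbitrary, rescaling $\eps$ gives the performance guarantee.

The policy applies Proposition~\ref{prop:horizon} exactly $(s+1)\kappa$ times. The horizons have encoding length $O(s\kappa)$, and each $\bm I_k$ arises from the input by deleting jobs and possible values and renormalizing the probabilities. This gives the running time.
\end{proof}

\section{Policies for a bounded time horizon}\label{sec:horizon}

We now prove Proposition~\ref{prop:horizon}. Integrality of the data is not needed here, so we scale time and weights such that $T=W=1$. We may assume that $1/\eta\ge2$ is an integer, and it suffices to prove the proposition with $10\eta$ in place of~$\eta$. Lemmas~\ref{lem:many-lower} and~\ref{lem:many-upper} do so for $m\ge\eta^{-2}$, and Lemmas~\ref{lem:few-lower} and~\ref{lem:few-upper} do so for $m<\eta^{-2}$.

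In both cases we use McNaughton's wrap-around rule~\cite{McN59}: prescribed amounts of service that are at most $L$ each and at most $mL$ in total can be provided within an interval of length~$L$.

\subsection{Many machines}

Assume that $m\ge\eta^{-2}$. We divide time into \emph{slots} of length $\tau\coloneqq\eta^2$ and each slot into $n$ \emph{cells} of length $g\coloneqq\tau/n$. Let $N\coloneqq1/\tau$, and let $\hat{\bm p}_j$ be $\bm p_j$ rounded up to a multiple of~$g$.

A \emph{plan} for job~$j$ is a sequence $0=a_0\le a_1\le\dots\le a_N$ of multiples of~$g$ such that $a_h-a_{h-1}\le\tau$ for all $h$, and $a_h=0$ whenever $h\tau\le r_j$. Under this plan, the \emph{$h$-th demand} and the \emph{charge} of $j$ are
\[\min\{\hat{\bm p}_j,a_h\}-\min\{\hat{\bm p}_j,a_{h-1}\}\qquad\text{and}\qquad w_j\tau\cdot\bigl|\{h\in[N]:\bm p_j>a_h\}\bigr|,\]
respectively. Consider the problem of choosing for each job a random plan, independent of its processing time, so as to minimize the expected total charge subject to the following constraint: for every $h\in[N]$, the expected sum of the $h$-th demands is at most $(m+1)\tau$. Let $\Phi$ be the optimal value.

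The plans for a job are the paths in a layered graph with nodes $(h,a_h)$, and the expected charge and demands are additive over the arcs. The problem is thus a linear program of polynomial size, with a unit flow for each job and $N$ side constraints. By flow decomposition, we can compute an optimal solution that uses polynomially many plans.

\begin{lemma}\label{lem:many-lower}
$\Phi\le\OPT_1$.
\end{lemma}
\begin{proof}
For a policy $\Pi$ take the functions $\bm a_j$ from Lemma~\ref{lem:basic}(a), and round the values $\bm a_j(h\tau)$ up to multiples of~$g$. This is a random plan for $j$ that is independent of $\bm p_j$. Its $h$-th demand exceeds the service that $j$ receives during $((h-1)\tau,h\tau]$ by at most~$g$. So the $h$-th demands sum to at most $m\tau+ng=(m+1)\tau$. If $\bm p_j$ exceeds the $h$-th entry of the plan, then $\bm C_j^\Pi>h\tau$. Hence the charge of $j$ is at most $w_j\min\{\bm C_j^\Pi,1\}$.
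\end{proof}

\begin{lemma}\label{lem:many-upper}
One can compute a deterministic policy $\Pi_1$ with $\cost_1(\Pi_1)\le\Phi+10\eta$.
\end{lemma}
\begin{proof}
We begin with a randomized policy. Independently for each job~$j$, draw a plan from the optimal solution and an offset $\bm\alpha_j$ uniformly from $\{\eta/n,2\eta/n,\dots,1\}$. In the \emph{virtual schedule}, which has unlimited capacity, the $h$-th demand of $j$ is processed without interruption from time $h\tau+\bm\alpha_j\eta$ on. The demands of one job do not overlap, and each occupies whole cells. A positive $h$-th demand implies $r_j<h\tau$, so the release dates are respected. The virtual schedule ends by time $1+\tau+\eta\le2$.

Let $\bm X_t$ be the number of jobs processed in cell~$t$ of $[0,2]$, and let $\mu_t\coloneqq\E[\bm X_t]$. Without the offsets, these expected numbers would sum to at most $(m+1)n$ over the cells of any slot. The offsets replace each number by an average over $n/\eta$ consecutive cells, which meet at most $1/\eta+1$ slots. Therefore
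\begin{equation}\label{eq:mu}
\mu_t\le(1+\eta)(m+1)\le(1+2\eta)m\qquad\text{and}\qquad g\sum_t\mu_t\le m+1.
\end{equation}

The real policy executes the cells one after another. When a cell begins, it is known which jobs are processed in it. By the wrap-around rule, each of them can be given $g$ units of service within $g\max\{1,\bm X_t/m\}$ time units. Using \eqref{eq:mu} and $|x|\le\eta+x^2/\eta$, the total delay against the virtual schedule is
\[\bm Z\coloneqq g\sum_t\Bigl(\frac{\bm X_t}m-1\Bigr)^+\le g\sum_t\Bigl(2\eta+\frac{|\bm X_t-\mu_t|}m\Bigr)\le6\eta+\frac g{\eta m^2}\sum_t(\bm X_t-\mu_t)^2.\]
If $h$ is the first index with $\bm p_j\le a_h$, then the charge of $j$ is $w_j(h-1)\tau$, and $j$ finishes by time $(h+1)\tau+\eta+\bm Z$. If there is no such index, the charge is $w_j$. In both cases $w_j\min\{\bm C_j,1\}$ exceeds the charge by at most $w_j(2\tau+\eta+\bm Z)\le w_j(2\eta+\bm Z)$. Summing over the jobs gives
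\begin{equation}\label{eq:Psi}
\sum_jw_j\min\{\bm C_j,1\}\le\bm\Psi+8\eta,\qquad\text{where }\bm\Psi\coloneqq\text{total charge}+\frac g{\eta m^2}\sum_t(\bm X_t-\mu_t)^2.
\end{equation}
Each $\bm X_t$ is a sum of independent indicators, so its variance is at most $\mu_t$. By \eqref{eq:mu},
\[\E[\bm\Psi]\le\Phi+\frac{m+1}{\eta m^2}\le\Phi+2\eta.\]

Finally, we remove the randomness, keeping the numbers $\mu_t$ fixed. We go through the jobs and give each job the plan and offset, among its polynomially many options, that minimize the conditional expectation of $\bm\Psi$. This can be evaluated in polynomial time, because the $\bm X_t$ remain sums of independent indicators. The conditional expectation never increases. Since \eqref{eq:Psi} holds for every choice of plans and offsets, the lemma follows.
\end{proof}

\subsection{Few machines}

Assume now that $m<\eta^{-2}$. For a positive integer~$b$ define
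\[N\coloneqq\frac{b+1}\eta,\quad\tau\coloneqq\frac1N,\quad\gamma\coloneqq\frac{\eta\tau}{b+N},\quad\delta\coloneqq\eta^2\tau^2,\quad G\coloneqq\frac{2m}\gamma+1,\quad\omega(b)\coloneqq\min\Bigl\{\frac{\eta\delta}m,\frac{\eta^2}{N^2G^2}\Bigr\}.\]
Note that $\tau$ is a multiple of $\gamma$ and that $1/\omega(b)$ is an integer larger than~$b$. Let $b_0\coloneqq1$ and $b_{i+1}\coloneqq1/\omega(b_i)$. The ranges $[1/b_{i+1},1/b_i)$ for $i=0,\dots,1/\eta-1$ are disjoint, so for one of them the jobs with weights in this range have total weight at most~$\eta$. We fix $b\coloneqq b_i$ for this~$i$, together with the corresponding parameters and $\omega\coloneqq\omega(b)$. All of them, and their reciprocals, are bounded by a function of~$\eta$.

A job is \emph{heavy} if $w_j\ge1/b$, \emph{light} if $w_j<\omega$, and \emph{medium} otherwise. There are at most $b$ heavy jobs, and the medium jobs have total weight at most~$\eta$. For $c\in[N]$, \emph{class}~$c$ consists of the light jobs with $(c-1)\tau\le r_j<c\tau$. Let $R_c$ be the function from Section~\ref{sec:counterparts} for this class and the cut-off~$\delta$.

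In the \emph{surrogate problem}, a planner maintains a counter $z_j$ for each heavy job and a counter $y_c$ for each class, all initially zero. A heavy job is \emph{done} as soon as $z_j\ge\bm p_j$, and the planner is then told $\bm p_j$. The counter $y_c$ is the current position in the WSPT schedule of class~$c$. In each step $h=1,\dots,N$ the following happens.
\begin{enumerate}
\item Every heavy job with $(h-1)\tau\le r_j<h\tau$ gets a head start $z_j\coloneqq\tau$.
\item The planner raises the counters of heavy jobs with $r_j<h\tau$ and of classes $c\le h$ by multiples of~$\gamma$. Each $z_j$ may be raised by at most $\tau$, and the increments may sum to at most $(1+\eta)m\tau$.
\item The planner pays $\tau\cdot\bigl(1-\sum_{j\text{ done}}w_j-\sum_cR_c(y_c)\bigr)$.
\end{enumerate}
Let $\Phi$ be the minimum expected total payment.

Given the past, the processing times of the heavy jobs that are not done are independent and conditioned only on $\bm p_j>z_j$. So this is a Markov decision process whose state consists of $h$, the counters, and the set of jobs that are done. The numbers of states and actions are bounded by a function of~$\eta$, and the transition probabilities and payments can be computed in polynomial time. Backward induction yields $\Phi$ and a deterministic rule that depends only on the state and is optimal among all planners, including randomized ones.

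\begin{lemma}\label{lem:few-lower}
$\Phi\le\OPT_1+3\eta$.
\end{lemma}
\begin{proof}
Let $\Pi$ be a policy. We describe a planner that simulates $\Pi$, using the true processing times of the heavy jobs and private samples for all other jobs. In step~$h$ it advances the simulation from time $(h-1)\tau$ to time $h\tau$. It raises each counter by the service that the heavy job or class receives in this interval, rounded up to a multiple of~$\gamma$. This is allowed, since the increments sum to at most $m\tau+(b+N)\gamma\le(1+\eta)m\tau$.

The planner has the information needed for this. Because of the head start, every heavy job with $r_j<h\tau$ has a counter that exceeds its simulated service at time $(h-1)\tau$ by at least~$\tau$. Hence, when the planner has to decide in step~$h$, either $\bm p_j$ is known or $j$ cannot finish by time $h\tau$. In particular, all heavy jobs finished under $\Pi$ by time $h\tau$ are done.

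Fix $h$, and let $\bm y_c$ be the counter of class~$c$ after step~$h$. It is at least the total service of the class at time $h\tau$, and it is one of the $G$ multiples of $\gamma$ in $[0,2m]$. For each class~$c$ and each such multiple~$y$, let $\bm M_{c,y}$ be the random variable from Lemma~\ref{lem:lower} for $t=h\tau$. As the jobs are light, $\E[|\bm M_{c,y}|]\le\sqrt\omega$. The light jobs with $\bm p_j\le\delta$ that are finished by time $h\tau$ have total weight at most
\[\sum_c\bigl(R_c(\bm y_c)+\bm M_{c,\bm y_c}\bigr)\le\sum_cR_c(\bm y_c)+\sum_{c,y}|\bm M_{c,y}|,\]
and the last sum has expectation at most $NG\sqrt\omega\le\eta$. At most $m/\delta$ light jobs with $\bm p_j>\delta$ can be finished by time~$1$, and they weigh at most $m\omega/\delta\le\eta$. The medium jobs weigh at most $\eta$ as well.

So the expected payment in step~$h$ is at most $\tau\cdot(\E[\bm U^\Pi(h\tau)]+3\eta)$. Since $\bm U^\Pi$ is non-increasing, the sum over all steps is at most $\cost_1(\Pi)+3\eta$.
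\end{proof}

\begin{lemma}\label{lem:few-upper}
One can compute a deterministic policy $\Pi_1$ with $\cost_1(\Pi_1)\le\Phi+7\eta$.
\end{lemma}
\begin{proof}
We let the real jobs follow the optimal rule for the surrogate problem. A quantum of a job in class~$c$ is \emph{due} if its counterpart is completed by time $y_c$ in the WSPT schedule of the class. The due quanta of a job form an initial segment of its quanta. The end of the last one, or $0$ if there is none, is the job's \emph{target}. Targets never exceed~$\delta$.

The policy waits for $\tau$ time units and then executes one \emph{round} for each step~$h$. First, the new heavy jobs receive their head starts one after another. Then the policy raises the counters as prescribed by the rule and begins the \emph{main part} of the round. It reserves machine time for the increments of the heavy jobs by the wrap-around rule in an interval of length $(1+\eta)\tau$. At any moment, the machines that are not reserved process unfinished light jobs that are below their targets, in order of index. The round ends when the interval is over and every light job has finished or reached its target.

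Round~$h$ begins no earlier than time $h\tau$, so the release dates are respected. The service of a heavy job after each head start and after each round is $\min\{\bm p_j,z_j\}$. So a heavy job is done exactly if it is finished, and the policy can observe the state. The counters depend only on the processing times of the heavy jobs. We condition on these, which fixes all targets and leaves the light jobs independent.

Let $\bm L_h$ be the length of the main part of round~$h$. Let $H$ be the sum of the increments of the heavy jobs, and let $\bm S$ be the total service of the light jobs in this round. Consider the light job that is served last. Until it stops, at every moment either this job is running or all machines are reserved or busy. It runs for at most $\delta$ time units, so
\[\bm L_h\le\max\Bigl\{(1+\eta)\tau,\ \frac{H+\bm S}m+\delta\Bigr\}.\]
The expectation of $\bm S$ is the total length of the counterparts of the quanta that become due in this round. In each class this length exceeds the increment of $y_c$ by at most~$\delta$. Hence
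\[H+\E[\bm S]\le(1+\eta)m\tau+N\delta\le(1+2\eta)m\tau\le2m\tau.\]
Moreover, $\bm S$ is a sum of independent variables with values in $[0,\delta]$. Its variance is therefore at most $2m\tau\delta$, which gives $\E[|\bm S-\E[\bm S]|]\le\eta m\tau$. It follows that
\[\E[\bm L_h]\le(1+2\eta)\tau+\eta\tau+\delta\le(1+4\eta)\tau.\]
Let $\bm Z\coloneqq(b+1)\tau+\sum_h(\bm L_h-\tau)$. Every round~$h$ ends by time $h\tau+\bm Z$, and $\E[\bm Z]\le5\eta$.

Let $\bm F_h$ be the weight that is unfinished after round~$h$. The expected finished weight in class~$c$ is the total weight of the counterparts of its due quanta, which is at least $R_c(y_c)-\omega$. So $\tau\E[\bm F_h]$ exceeds the payment in step~$h$ by at most $\tau N\omega\le\tau\eta$.

A job that finishes in round~$h$ is counted in $\bm F_1,\dots,\bm F_{h-1}$ and has a completion time of at most $(h-1)\tau+\tau+\bm Z$. A job that never finishes is counted in all $\bm F_h$. Removing the conditioning, we conclude that
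\[\cost_1(\Pi_1)\le\tau\sum_{h=1}^N\E[\bm F_h]+\tau+\E[\bm Z]\le(\Phi+\eta)+\eta+5\eta.\qedhere\]
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

Theorem~\ref{thm:main} determines the approximability of preemptive stochastic scheduling on identical machines for distributions given by explicit lists. The function $f$ that results from our proof is multiply exponential, and it would be useful to have a scheme with a moderate dependence on~$\eps$. Unlike the policy of Megow and Vredeveld, ours needs to know all jobs in advance, so the best competitive ratio for online arrivals remains open.

Preemption is essential for Section~\ref{sec:main}. It guarantees that all machines are available at the start of a stage, whatever has happened before. Without preemption, a machine may still be blocked by a job from a much earlier stage, and the stage cannot be compared to a fresh run of the optimal policy.

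On the other hand, the argument in Section~\ref{sec:main} does not rely on the machines being identical. For unrelated machines the deterministic problem is APX-hard~\cite{Sit17}, but for uniformly related machines it has an approximation scheme~\cite{CK01}. Does Proposition~\ref{prop:horizon}, and with it Theorem~\ref{thm:main}, extend to uniformly related machines?

\end{document}
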